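# Burau Representation and Zeros of Random Link Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the zeros of the Alexander polynomial of a long random braid almost surely approach a fixed distribution, given by Lyapunov exponents of the Burau representation. For positive 3-braids this is a conjecture of Dunfield and Tiozzo. We prove it for every number of strands and every finitely supported generating random walk, and also for the Jones polynomial and all the $sl_N$ polynomials. The spans and the Mahler measures of these polynomials obey laws of large numbers. For positive braids, the Markov process of the Burau matrix shows that the limit for the Alexander polynomial has compact support.

## §1. The story so far: Burau matrices and their zeros

Let $n\ge3$ and $\Lambda=\mathbb Z[t,t^{-1}]$. The Burau representation sends the generator $\sigma_i$ of the braid group $B_n$ to
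$$\beta_i=I_{i-1}\oplus\begin{pmatrix}1-t&t\\1&0\end{pmatrix}\oplus I_{n-i-1}.$$
Every row sums to 1, so the row vectors with sum zero form an invariant module. Let $B(w)$ be the matrix of a braid $w$ on this module. Up to a factor $\pm t^{j/2}$, the Alexander polynomial of the closure of $w$ is given by
$$(1+t+\dots+t^{n-1})\,\Delta(t)=\det(1-B(w))=\sum_{k=0}^{n-1}(-1)^k\operatorname{tr}\textstyle\bigwedge^kB(w).\tag{1.1}$$

Jones [11] observed that for a positive braid and $0<t<1$, the product of the $\beta_i$ describes a ball rolling along the strands. Lin, Tian and Wang [13] extended this walk to string links and studied its Markov process. By (1.1), the zeros of $\Delta$ are essentially the complex values of $t$ at which the transition matrix acquires a second eigenvalue 1. We ask where they lie when the braid is long.

Dehornoy [3] noticed patterns in the zeros for positive braids. Dunfield and Tiozzo [7] studied random positive 3-braids. They attached a *bifurcation measure* to the Lyapunov exponent of $B$, and conjectured that it is the limit distribution of the zeros. They proved this on a region of positive mass. Their model was the theorem of Deroin and Dujardin [4] on a single trace in a family of representations into $PSL_2(\mathbb C)$.

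The difficulty is that (1.1) is a sum of several traces. Where two of them grow at the same rate, they may cancel. We will rule out such cancellation without any information on the set where the rates agree.

We work with the Hecke algebra. For each Young diagram $\lambda$ with $n$ boxes there is a representation $\rho_\lambda:B_n\to GL(d_\lambda,\Lambda)$ with $(\rho_\lambda(\sigma_i)-1)(\rho_\lambda(\sigma_i)+t)=0$. Put
$$J=\{e^{i\theta}:|\theta|<2\pi/n\}.$$
We use the following facts [5, 11, 16].

1. The only one-dimensional ones are $\rho_{(n)}:\sigma_i\mapsto1$ and $\rho_{(1^n)}:\sigma_i\mapsto-t$. We may take $\rho_{(n-k,1^k)}=\bigwedge^kB$.
2. If $t\in\mathbb C^*$ is not a root of unity, or if $t\in J$, the $\rho_\lambda$ are irreducible and pairwise inequivalent.
3. If $t\in J$, each $\rho_\lambda$ preserves a positive definite Hermitian form.

Let $e(w)$ be the exponent sum of $w$. Define $\alpha_\lambda\in[0,1]$ by $\det\rho_\lambda(w)=(-t)^{\alpha_\lambda d_\lambda e(w)}$.

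Fix coefficients $c_\lambda\in\Lambda$ and put
$$P_w(t)=\sum_\lambda c_\lambda(t)\operatorname{tr}\rho_\lambda(w).\tag{1.2}$$
Let $Y$ be the set of $\lambda$ with $c_\lambda\neq0$, and let $Y'$ consist of those $\lambda\in Y$ with $d_\lambda>1$. We always assume that $Y'$ is not empty.

Formula (1.1) has the form (1.2). So does the formula for the Jones polynomial, which reads, up to $\pm t^{j/2}$,
$$(1+t)V(t)=\sum_{0\le k\le n/2}(t^k+\dots+t^{n-k})\operatorname{tr}\rho_{(n-k,k)}(w).$$
After clearing a fixed denominator, the same holds for each $sl_N$ specialization of the HOMFLY polynomial, $N\ge2$ [11]. Fixed factors and monomials affect none of the limiting distributions below.

Now let $\mu$ be a probability measure on $B_n$ whose support is finite and generates $B_n$ as a group. Let $g_1,g_2,\dots$ be independent with law $\mu$. Put $w_m=g_1\cdots g_m$ and $\bar e=\mathbb E\,e(g_1)$. The *Lyapunov exponent* of $\rho_\lambda$ at $t\in\mathbb C^*$ is
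$$L_\lambda(t)=\lim_{m\to\infty}\frac1m\,\mathbb E\log\|\rho_\lambda(w_m)(t)\|.$$
For any operator norm, this limit is also the infimum over $m$. The determinant gives
$$L_\lambda(t)\ge\alpha_\lambda\bar e\log|t|.\tag{1.3}$$
Along $m=2^j$, $L_\lambda$ is a decreasing limit of subharmonic functions, so it is subharmonic. We define
$$U=\max_{\lambda\in Y}L_\lambda,\qquad \nu=\frac1{2\pi}\nabla^2U.$$
Thus $\nu$ is a positive measure on $\mathbb C^*$.

## §2. The limit distribution

This section contains the two main theorems. Write $P_m$ for $P_{w_m}$. Let $\nu_m$ be $1/m$ times the counting measure of the zeros of $P_m$ in $\mathbb C^*$, with multiplicity. Let $M(P)$ be the Mahler measure, so that $\log M(P)$ is the mean of $\log|P|$ on the unit circle.

**Theorem A.** *Almost surely, $P_m\ne0$ for all large $m$, and $\frac1m\log|P_m|\to U$ in $L^1_{\rm loc}(\mathbb C^*)$.*

**Theorem B.** *The measure $\nu$ is finite. Almost surely, $\int f\,d\nu_m\to\int f\,d\nu$ for every bounded continuous function $f$ on $\mathbb C^*$, and*
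$$\frac{\operatorname{span}P_m}{m}\to\nu(\mathbb C^*),\qquad \frac{\log M(P_m)}m\to\frac1{2\pi}\int_0^{2\pi}U(e^{i\theta})\,d\theta.$$

We begin with a simple consequence of integrality. For $R>1$ let $A_R=\{1/R\le|t|\le R\}$.

**Observation.** *Let $f\in\Lambda$ be nonzero, with exponents in $[-N,N]$, where $N\ge1$. If $s>N\log R$, then*
$$\operatorname{area}\{t\in A_R:|f(t)|<e^{-s}\}\le2\pi NR\,e^{-s/N}.$$

*Proof.* The polynomial $t^Nf$ has degree at most $2N$, and its leading coefficient has modulus at least 1. At a point of the given set, its modulus is less than $R^Ne^{-s}<1$. So that point lies within $(R^Ne^{-s})^{1/2N}$ of one of at most $2N$ roots. ∎

Put $D=1+\sum_{\lambda\in Y'}d_\lambda^2$. For a braid $v$, let $x(v)\in\Lambda^D$ be the row vector consisting of 1 followed by all entries of the matrices $\rho_\lambda(v)$, $\lambda\in Y'$. For braids $v_1,\dots,v_D$, let $\delta(v_1,\dots,v_D)\in\Lambda$ be the determinant with rows $x(v_1),\dots,x(v_D)$.

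**Proposition 2.1.** *There are $b,C>0$ with the following property. If $v_1,\dots,v_D$ are independent copies of $w_k$, then*
$$\mathbb P\big(e(v_1)=\dots=e(v_D)\ \text{ and }\ \delta(v_1,\dots,v_D)=0\big)\le C\exp(-k^b).$$

The proposition is proved in §3. The idea of using integrality to pass from lying on a variety to lying near it is familiar from work on spectral gaps, such as that of Bourgain and Gamburd [2].

*Proof of Theorem A.* Fix $R>1$ and $\epsilon>0$. The constants below may depend on these, but not on $m$.

Let $k=\lfloor\sqrt m\rfloor$ and write $w_m=uv$, with $u=w_{m-k}$. Then $v$ is independent of $u$ and has the law of $w_k$. On $A_R$ the entries of $x(v)$ are bounded by $C^k$. Their exponents, and also $e(v)$, lie in $[-Ck,Ck]$.

The one-dimensional terms of $P_w$ add up to $q_{e(w)}$, where
$$q_a=c_{(n)}+c_{(1^n)}(-t)^a.$$
For an integer $a$ and a point $t$, define a linear form on $\mathbb C^D$ by
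$$\phi_{u,a,t}\big(z_0,(Z_\lambda)\big)=q_{e(u)+a}(t)\,z_0+\sum_{\lambda\in Y'}c_\lambda(t)\operatorname{tr}\big(\rho_\lambda(u)(t)\,Z_\lambda\big).$$
Let $\|\phi\|$ be the largest modulus of a coefficient of $\phi$. We have
$$P_{uv}(t)=\phi_{u,e(v),t}\big(x(v)(t)\big).\tag{2.1}$$
Call $t$ *bad* for $(u,v)$ if
$$|P_{uv}(t)|<e^{-\epsilon m}\,\|\phi_{u,e(v),t}\|.$$

We first show that bad points are rare. Fix $u$ and $a$. Let $p(t)$ be the probability, over $v$, that $e(v)=a$ and $t$ is bad. Then $p(t)^D$ is the probability that this happens for each of $D$ independent copies $v_1,\dots,v_D$.

When it does, the single nonzero form $\phi=\phi_{u,a,t}$ is small on all the rows $x(v_j)(t)$. Cramer's rule gives
$$|\delta(v_1,\dots,v_D)(t)|\,\|\phi\|\le D!\,C^{kD}e^{-\epsilon m}\|\phi\|.$$
So $|\delta(t)|<e^{-\epsilon m/2}$ if $m$ is large.

The polynomial $\delta$ has exponents in $[-N,N]$, with $N=O(\sqrt m)$. We use Proposition 2.1 when $\delta=0$ and the Observation otherwise. By Fubini's theorem,
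$$\int_{A_R}p(t)^D\,d\!\operatorname{area}\le C\exp(-k^b)+2\pi NR\,e^{-\epsilon m/2N}.$$
The right side is at most $\exp(-m^{b'})$ for some $b'>0$ and all large $m$, uniformly in $u$ and $a$.

Apply Hölder's inequality, sum over the $O(k)$ values of $a$, and average over $u$. The expected area of the bad set in $A_R$ at time $m$ is then
$$O\big(\sqrt m\,\exp(-m^{b'}/D)\big),$$
which is summable in $m$. So, almost surely, almost every $t\in A_R$ is bad only finitely often.

Let $R\to\infty$ and $\epsilon\to0$ along sequences. Formula (2.1) also gives $|P_m(t)|\le DC^k\|\phi_{u,e(v),t}\|$. Hence, almost surely, for almost every $t$,
$$\log|P_m(t)|=\log\|\phi_{u,e(v),t}\|+o(m).\tag{2.2}$$

It remains to find the growth of the coefficients of $\phi$. By the theorem of Furstenberg and Kesten [9] and Fubini's theorem, almost surely
$$\frac1m\log\|\rho_\lambda(w_{m-k})(t)\|\to L_\lambda(t)$$
for almost every $t$. We may assume that $|t|\neq1$ and that $c_\lambda(t)\ne0$ for all $\lambda\in Y$. The remaining coefficient is $q_{e(w_m)}(t)$, and $e(w_m)/m\to\bar e$. There are two cases.

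If $\bar e\ne0$, the two possible terms of $q_{e(w_m)}(t)$ have the different growth rates $L_{(n)}=0$ and $L_{(1^n)}=\bar e\log|t|$. Their sum therefore grows at the larger of the rates that are present.

If $\bar e=0$, both rates are 0. By (1.3), every $\lambda\in Y'$ has $L_\lambda\ge0$. So this coefficient affects neither the growth of $\|\phi\|$ nor the value of $U$.

In both cases (2.2) shows that, almost surely, $\frac1m\log|P_m|\to U$ almost everywhere. In particular $P_m\neq0$ for large $m$.

The functions $\frac1m\log|P_m|$ are subharmonic and locally uniformly bounded above. Any sequence of such functions either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ [10, Theorem 4.1.9]. Since the almost everywhere limit is $U$, the whole sequence converges to $U$ in $L^1_{\rm loc}$. ∎

*Proof of Theorem B.* Taking Laplacians in Theorem A gives $\int f\,d\nu_m\to\int f\,d\nu$ for continuous $f$ with compact support in $\mathbb C^*$. We must show that no mass escapes to $0$ or $\infty$.

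On the unit circle $|P_m|\le C^m$, and the lowest coefficient of $P_m$ is a nonzero integer. Jensen's formula gives
$$\sum_{P_m(z)=0,\ 0<|z|<1}\log\frac1{|z|}\le m\log C.$$
The same argument applies to $P_m(1/t)$. Therefore
$$\nu_m(\mathbb C^*\setminus A_R)\le\frac{2\log C}{\log R}.$$
The masses $\nu_m(\mathbb C^*)=(\operatorname{span}P_m)/m$ are also bounded. This proves that $\nu$ is finite, and proves convergence for all bounded continuous $f$. The statement on spans is the case $f=1$.

Finally, the mean of $\frac1m\log|P_m|$ on the circle $|t|=e^s$ is a convex function of $s$. By Theorem A these functions converge in $L^1_{\rm loc}(\mathbb R)$ to the corresponding mean of $U$, which is also convex. So they converge at every $s$. Take $s=0$. ∎

**Example.** Let $n=3$, and let $\mu$ give probability $1/2$ to each of $\sigma_1$ and $\sigma_2$. For the Alexander polynomial,
$$P_m=1-\operatorname{tr}B(w_m)+(-t)^m,\qquad U=\max\big(0,\ L_{(2,1)},\ \log|t|\big).$$
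Here $\nu$ is the bifurcation measure of [7], and Theorem B proves the conjecture recalled in §1.

## §3. Escape from hypersurfaces

In this section we prove Proposition 2.1, by specializing $t$ to a point where the representations are unitary.

Fix a transcendental number $\tau\in J$. For $\lambda\in Y'$, choose a basis in which $\rho_\lambda$, evaluated at $\tau$, is unitary. Call the resulting representation $r_\lambda$, and let $r=\bigoplus_{\lambda\in Y'}r_\lambda$. We need two lemmas.

**Lemma 1.** *There are a compact connected semisimple group $K\subset\prod_{\lambda\in Y'}U(d_\lambda)$, a homomorphism $\pi:B_n\to K$ and nonzero scalars $z_\lambda$ such that:*

1. *the $\lambda$-block of $\pi(w)$ is $z_\lambda^{-e(w)}r_\lambda(w)$;*
2. *the constant 1 and the entries of the blocks are linearly independent functions on $K$;*
3. *for some $j$, the elements $\pi(a^{-1}a')$, with $a,a'$ in the support of $\mu^{*j}$, generate a dense subgroup of $K$.*

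**Lemma 2.** *Let $G$ be a compact connected semisimple group of unitary matrices, and let $\eta$ be a finitely supported probability measure on $G$. Suppose that for some $j$ the elements $a^{-1}a'$, with $a,a'$ in the support of $\eta^{*j}$, generate a dense subgroup. Let $F$ be a polynomial in the matrix entries that does not vanish identically on $G$. Then there are $b,C>0$ such that, for all $k$,*
$$\eta^{*k}\{F=0\}\le C\exp(-k^b).$$

We deduce the proposition first and prove the lemmas afterwards.

*Proof of Proposition 2.1.* Let $G=K^D$ and $\eta=(\pi_*\mu)^{\otimes D}$. The hypothesis on $\eta$ in Lemma 2 follows from Lemma 1(3), since the $D$ coordinates can be varied one at a time.

Let $F(h_1,\dots,h_D)$ be the determinant whose $i$-th row consists of 1 and the block entries of $h_i$. By Lemma 1(2), $F$ does not vanish identically on $G$.

Suppose that $v_1,\dots,v_D$ have the same exponent sum. Then $F(\pi(v_1),\dots,\pi(v_D))$ is obtained from $\delta(v_1,\dots,v_D)(\tau)$ by changing bases and rescaling columns. So it vanishes when $\delta=0$. Now apply Lemma 2. ∎

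*Proof of Lemma 1.* Let $H$ be the closure of $r(B_n)$. Each $r(\sigma_i)$ has only the eigenvalues $1$ and $-\tau$, and $-\tau$ has infinite order. So the closure of the group generated by $r(\sigma_i)$ is a circle. These circles generate a dense subgroup of $H$, and hence $H$ is connected.

It follows that $K=[H,H]$ is compact, connected and semisimple, and that $H=KZ$, where $Z$ is the center of $H$. The image under $r$ of $[B_n,B_n]$ is dense in $K$. By Schur's lemma, $Z$ acts on each block by scalars.

Choose $z=(z_\lambda)\in Z$ with $r(\sigma_1)\in Kz$. All the $\sigma_i$ are conjugate, so $\pi(w)=z^{-e(w)}r(w)$ is a homomorphism into $K$. Its image is dense. This gives (1).

Each block is irreducible under $K$, because $H=KZ$. It is nontrivial, because $d_\lambda>1$. Suppose that the blocks $\lambda$ and $\lambda'$ are equivalent under $K$. Then $r_{\lambda'}$ is equivalent to $w\mapsto c^{e(w)}r_\lambda(w)$ for some scalar $c$.

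Both $r_\lambda(\sigma_1)$ and $r_{\lambda'}(\sigma_1)$ have spectrum exactly $\{1,-\tau\}$; otherwise all the generators would act as scalars. So $\{c,-c\tau\}=\{1,-\tau\}$. Since $\tau^2\ne1$, we get $c=1$, and then $\lambda=\lambda'$. Now (2) follows from Schur orthogonality.

For (3), let $K_j$ be the closure of the group in question. For $g$ in the support of $\mu$ we have
$$a^{-1}a'=(ga)^{-1}(ga'),\qquad g^{-1}(a^{-1}a')g=(ag)^{-1}(a'g).$$
Hence $K_j\subset K_{j+1}$ and $\pi(g)^{-1}K_j\,\pi(g)\subset K_{j+1}$.

Let $K_\infty$ be the closure of $\bigcup K_j$. A compact Lie group cannot properly contain an isomorphic closed subgroup, so each $\pi(g)$ normalizes $K_\infty$. Thus $K_\infty$ is normal in $K$. All the $\pi(g)$ have the same image in $K/K_\infty$, so this quotient is abelian. As $K$ is semisimple, $K_\infty=K$.

The identity components of the $K_j$ are eventually equal to one group $K_*$, which is then normal in $K$. The connected semisimple group $K/K_*$ contains a dense increasing union of finite subgroups. By Jordan's theorem on finite linear groups, there is an $N$ such that the $N$-th powers in this union commute. By density, all $N$-th powers in $K/K_*$ commute. Every element of a compact connected Lie group is an $N$-th power. So $K/K_*$ is abelian, hence trivial, and $K_j=K$ for large $j$. ∎

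The proof of Lemma 2 follows the method of Dolgopyat [6]; see also Varjú [15]. It uses the Solovay–Kitaev theorem, in the following form (see [12]):

*If a finite symmetric set $S$ generates a dense subgroup of a compact connected semisimple Lie group $G$, there are $A,C>0$ such that, for $0<\epsilon<1/2$, every element of $G$ is within $\epsilon$ of a product of at most $C\log^A(1/\epsilon)$ elements of $S$.*

*Proof of Lemma 2.* Let $S$ be the set of the elements $a^{-1}a'$ in the statement. For $d\ge2$, let $E_d\subset L^2(G)$ be the space of polynomials of degree at most $d$ in the entries and their conjugates. It is invariant under the right translations $T_g$, and $\dim E_d\le(d+1)^C$.

Every irreducible constituent of $E_d$ occurs in a tensor product of at most $d$ copies of the defining representation and its conjugate. So on $E_d$ we have $\|T_g-T_h\|\le d\,\|g-h\|$.

Let $f\in E_d$ have mean 0 and norm 1. The average of $\|T_gf-f\|^2$ over $G$ is 2, so $\|T_gf-f\|\ge\sqrt2$ for some $g$. Approximate $g$ within $1/(4d)$ by a word $h$ in $S$ of length $\ell\le C\log^Ad$. Then $\|T_hf-f\|\ge1$. Some letter $a^{-1}a'$ of $h$ therefore satisfies
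$$\|T_af-T_{a'}f\|\ge1/\ell.$$

Put $Q=\sum_g\eta(g)T_g$. Then
$$\|Q^jf\|^2=1-\frac12\sum_{a,a'}\eta^{*j}(a)\,\eta^{*j}(a')\,\|T_af-T_{a'}f\|^2\le1-\frac{c}{\log^{2A}d}.$$
On the translation invariant space $E_d$ we have $\|f\|_\infty\le(\dim E_d)^{1/2}\|f\|_2$. Also $\int f\,d\eta^{*k}=(Q^kf)(1)$. Hence, for every $f\in E_d$ with $|f|\le1$,
$$\Big|\int f\,d\eta^{*k}-\int_Gf\Big|\le C(d+1)^C\exp\Big(-\frac{ck}{\log^{2A}d}\Big).\tag{3.1}$$

Scale $F$ so that $|F|\le1$, and take $f=(1-|F|^2)^N$. Then $0\le f\le1$, $f=1$ where $F=0$, and $f$ has degree $O(N)$.

Since $F$ is a nonzero analytic function on a compact connected analytic manifold, the Haar measure of $\{|F|<\epsilon\}$ is at most $C\epsilon^\gamma$ for some $\gamma>0$. Taking $\epsilon=N^{-1/4}$ gives
$$\int_Gf\le CN^{-\gamma/4}+e^{-\sqrt N}.$$
Choose $N=\lceil\exp(k^{b_0})\rceil$ with $0<b_0<1/(2A+1)$. Then this integral and the error in (3.1) are both $O(\exp(-k^b))$ for every $b<b_0$. ∎

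## §4. The unit circle

The limit can be computed on the arc $J$, where the representations are unitary. Elsewhere on the circle they are unbounded, and this makes the Mahler measure grow. Let $\alpha_+$ and $\alpha_-$ be the largest and smallest $\alpha_\lambda$ with $\lambda\in Y$.

**Theorem C.** *The restriction of $\nu$ to $J$ is*
$$|\bar e|\,(\alpha_+-\alpha_-)\,\frac{d\theta}{2\pi}.$$
*If $(n-1,1)\in Y$, then the limits of $(\operatorname{span}P_m)/m$ and of $(\log M(P_m))/m$ in Theorem B are both positive.*

*Proof.* Fix $\lambda$ and $t\in J$, and write $\rho=\rho_\lambda$ and $\alpha=\alpha_\lambda$. Use the norm given by the invariant Hermitian form at $t$. We claim that, for real $s\to0$,
$$L_\lambda(te^s)=\alpha\bar e\,s+o(s).\tag{4.1}$$
The lower bound is (1.3).

For the upper bound, put $X(w)=t\,\rho(w)'\rho(w)^{-1}$, where the prime is the derivative in $t$. Then
$$X(w_m)=\sum_{i=1}^m\rho(w_{i-1})X(g_i)\rho(w_{i-1})^{-1},\qquad\operatorname{tr}X(g)=\alpha d_\lambda e(g).$$

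Let $\Phi(Z)=\mathbb E\,\rho(g_1)Z\rho(g_1)^{-1}$. This is an average of isometries for the Hilbert–Schmidt norm. A matrix fixed by $\Phi$ therefore commutes with $\rho(B_n)$, and is a scalar. So $1-\Phi$ is invertible on matrices of trace zero, and we can write
$$\mathbb EX(g_1)=\alpha\bar e\,I+Z-\Phi(Z)$$
for some $Z$. It follows that
$$X(w_m)-m\alpha\bar e\,I+\rho(w_m)Z\rho(w_m)^{-1}-Z$$
is a martingale with bounded increments. Hence $\mathbb E\|X(w_m)-m\alpha\bar e\,I\|\le C\sqrt m$.

For fixed $m$,
$$\rho(w_m)(te^s)=\big(I+sX(w_m)+O_m(s^2)\big)\,\rho(w_m)(t).$$
Since $L_\lambda$ is an infimum over $m$, we obtain
$$L_\lambda(te^s)\le\alpha\bar e\,s+C|s|/\sqrt m+O_m(s^2).$$
This proves (4.1).

By irreducibility the invariant form is unique up to scale, so it may be chosen to vary continuously on $J$. The case $m=1$ and (1.3) then give $|L_\lambda(te^s)|\le C|s|$ for small $s$, uniformly on compact subarcs of $J$.

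Let $\psi(\theta)$ be a smooth function with compact support in $J$. Let $\chi$ be a smooth function on $\mathbb R$ with compact support and $\chi(0)=1$. In the coordinates $t=e^{s+i\theta}$,
$$\int\psi(\theta)\chi(s/\epsilon)\,d\nu=\frac1{2\pi}\iint U\cdot\big(\psi''(\theta)\chi(s/\epsilon)+\epsilon^{-2}\psi(\theta)\chi''(s/\epsilon)\big)\,ds\,d\theta.$$
As $\epsilon\to0$, the left side tends to $\int_J\psi\,d\nu$. By (4.1) and dominated convergence, the right side tends to
$$\frac1{2\pi}\int\psi\,d\theta\cdot\int\max_{\lambda\in Y}(\alpha_\lambda\bar e\,y)\,\chi''(y)\,dy.$$
The last integral equals $|\bar e|(\alpha_+-\alpha_-)$. This proves the first statement.

Now suppose $(n-1,1)\in Y$. On the unit circle $U\ge0$, by (1.3). Let $t$ be transcendental, with $|t|=1$ and $\operatorname{Re}t<-1/2$.

The matrix $B(\sigma_1\sigma_2^{-1})$ has two eigenvalues with product 1 and sum $1-t-t^{-1}>2$. So the image of $B$ is unbounded, while its determinants have modulus 1. Its Zariski closure is connected, because each $B(\sigma_i)$ generates a dense subgroup of a one-dimensional torus. Being irreducible, the image therefore preserves no finite union of proper nonzero subspaces.

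Furstenberg's theorem says that a finitely supported walk generating such a group has a positive Lyapunov exponent ([8]; see [1] for complex matrices). So $U(t)>0$ for all these $t$, and the mean of $U$ on the circle is positive.

Finally, if $\nu$ were zero, $U$ would be harmonic on $\mathbb C^*$. It vanishes on $J$, so by analyticity it would vanish on the whole circle. This is a contradiction. ∎

For the Alexander polynomial $\alpha_+-\alpha_-=1$. For the Jones polynomial it equals $\frac{k(n-k+1)}{n(n-1)}$, where $k=\lfloor n/2\rfloor$. Both contain the term $(n-1,1)$.

## §5. Markov processes on positive braids

We return to the Alexander polynomial, so that $P_w=\det(1-B(w))$. Suppose that $\mu$ is supported on positive braids. For $0\le t\le1$, the unreduced Burau matrices are then the transition matrices of [11, 13].

**Theorem D.** *Almost surely, the zeros of the Alexander polynomial of the closure of $w_m$, counted with equal weights of total mass 1, converge in distribution to $\nu/\bar e$. This probability measure has the following properties.*

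1. *It is invariant under $t\mapsto1/t$.*
2. *Its support is a compact subset of $\mathbb C^*$ that misses $(0,1)\cup(1,\infty)$.*
3. *It gives mass exactly $2/n$ to the arc $J$, spread uniformly.*
4. *It gives positive mass to the complement of the unit circle.*

*Proof.* Fix $t\in[0,1)$. At a crossing $\sigma_i$, a ball in position $i$ or $i+1$ leaves in position $i$ with probability at least $1-t$. Suppose a positive word contains $\sigma_{n-1},\dots,\sigma_1$ in this order, not necessarily consecutively. Then a ball starting anywhere reaches position 1 with positive probability. So the first column of the transition matrix is positive, and the matrix strictly contracts vectors of sum zero in the $\ell^1$ norm. No transition matrix expands that norm.

Each $\sigma_i$ occurs in some element of the support of $\mu$, since the support generates $B_n$. So for some $m$, the word $w_m$ has the above form with positive probability. Thus
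$$\mathbb E\log\|B(w_m)(t)\|<0,$$
where the value $-\infty$ is allowed. The entries are polynomials in $t$, so this inequality persists in a complex neighborhood of $t$.

In that neighborhood $L_{(n-1,1)}<0$, and hence
$$L_{(n-k,1^k)}\le kL_{(n-1,1)}<0\qquad(k\ge1).$$
Only the term $L_{(n)}=0$ remains. So $U=0$ on $W\setminus\{0\}$, for some neighborhood $W$ of $[0,1)$ in $\mathbb C$.

By Squier [14], $B(w)(t)^{-1}$ is conjugate to the transpose of $B(w)(1/t)$. Therefore $P_w(t)=\pm t^{e(w)}P_w(1/t)$, and Theorem A gives
$$U(t)=\bar e\log|t|+U(1/t).$$
This proves (1) and (2). It also shows that $U=\bar e\log|t|$ near $\infty$, so $\nu$ has total mass $\bar e$. The convergence now follows from Theorem B, and (3) from Theorem C.

If (4) failed, $U$ would extend to a harmonic function on the open unit disk that vanishes near 0. It would then vanish on the disk. The mean of $U$ on $|t|=e^s$ is continuous in $s$, so its mean on the unit circle would be zero. This contradicts Theorem C. ∎

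*Remarks.*

(1) Theorem A uses the integrality of the matrices $\rho_\lambda$, but not that of the coefficients $c_\lambda$. It holds with the same proof for $c_\lambda\in\mathbb C[t,t^{-1}]$. So it also applies to the HOMFLY polynomial when the framing variable is fixed at a complex number, provided $Y'$ is not empty.

(2) The hypothesis $Y'\ne\emptyset$ cannot be dropped. If $P_w=1-(-t)^{e(w)}$ and $\mu$ is uniform on the $\sigma_i^{\pm1}$, then $P_m=0$ infinitely often.

(3) For $n=3$, Dunfield and Tiozzo [7] show that asymptotically at least about 69% of the zeros lie exactly on the unit circle, and they suggest that this is sharp. We do not decide that question. Theorem C computes $\nu$ only on $J$, and the limit does not distinguish zeros on the circle from zeros that approach it.
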